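\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\isom}{\operatorname{Isom}^+(\HH^4)}
\newcommand{\SO}{\operatorname{SO}^+}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bb}{\mathscr{B}}
\newcommand{\nn}{\mathscr{N}}
\newcommand{\rr}{\mathscr{R}}
\newcommand{\tree}{\mathscr{T}}
\newcommand{\bd}{\partial}
\newcommand{\es}{\emptyset}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ve}{\varepsilon}
\newcommand{\bit}{\itshape\bfseries}

\begin{document}

\title{On the discreteness problem in hyperbolic $4$-space}
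\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether finitely many isometries of the $4$-dimensional hyperbolic space, given by rational matrices, generate a discrete group. We also prove that no algorithm can decide whether finitely many elements of $\operatorname{SO}(4,1;\ZZ)$ generate a free group. Both results come from a construction in which the stabilizer of a parabolic fixed point records the outcome of a computation. The same construction produces finitely generated discrete groups in which the fixed point of an irrational screw translation has no precisely invariant horoball, and shows that the square-root shape of the Margulis region cannot be improved for finitely generated groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a group generated by finitely many orientation-preserving isometries of the hyperbolic space $\HH^n$, that is, by finitely many matrices in the identity component $\SO(n,1)$ of the Lorentz group. The {\bit discreteness problem} asks how to tell from the generators whether $\Gamma$ is discrete. Poincar\'e's polyhedron theorem and the Klein--Maskit combination theorems give sufficient conditions, while the inequalities of Shimizu \cite{Sh} and J{\o}rgensen \cite{J} give necessary ones. For two generators in dimension $2$, such conditions have been assembled into an algorithm \cite{G}. In dimension $3$, Kapovich \cite{K1} showed that the problem is undecidable for Blum--Shub--Smale machines, which take arbitrary real numbers as input. His theorem does not exclude an ordinary algorithm for matrices with rational or algebraic entries.

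A new feature appears in dimension $4$, where a parabolic isometry can rotate as it translates. In cylindrical coordinates on the upper half-space, such a {\bit screw translation} takes the form
$$
g_\alpha:(r,\theta,z,t)\mapsto(r,\theta+\alpha,z+1,t)\qquad(\theta,\alpha\in\RR/\ZZ),
$$
and it is called {\bit irrational} when $\alpha$ is. Erlandsson and Zakeri \cite{EZ1} showed that in a torsion-free discrete group an irrational screw translation forces the stabilizer $\Gamma_\infty$ to be cyclic, and they analyzed the shape of the corresponding cusp. In \cite{EZ2} they turned this analysis into a discreteness criterion which sharpens that of Waterman \cite{Wa}; see also Parker \cite{P}. Our first result shows that in this dimension no collection of criteria can be completed to a decision procedure.

\begin{thmA}
There is an integer $k$ for which no algorithm can decide whether $k$ given matrices in $\SO(4,1;\QQ)$ generate a discrete group.
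\end{thmA}

Here ``algorithm'' means Turing machine. Of course the same statement follows in every dimension $n\geq4$.

For integer matrices discreteness is automatic, and the natural question is whether the generators satisfy any relation. For semigroups of integer matrices this {\bit freeness problem} was proved undecidable by Klarner, Birget and Satterfield \cite{KBS}. For subgroups of arithmetic groups it is posed in the problem list \cite{KDK}, and to our knowledge it has remained open for groups of rational matrices in general.

\begin{thmB}
There is an integer $k$ for which no algorithm can decide whether $k$ given matrices in $\SO(4,1;\ZZ)$ generate a free group. In particular, the freeness problem for finitely generated subgroups of $\operatorname{SL}(d,\ZZ)$ is undecidable for every $d\geq5$.
\end{thmB}

It makes no difference whether one asks for the group to be abstractly free or for the given matrices to be a free basis. In both theorems all generators but one are fixed, and the last runs through the conjugates $s^ngs^{-n}$ of a single parabolic isometry $g$ (Theorem \ref{main}). In Theorem A this parabolic is an irrational screw translation.

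In \S\ref{sec:cusp} we apply the same construction to the geometry of cusps. A $\Gamma_\infty$-invariant subset of $\HH^4$ is {\bit precisely invariant} if every element of $\Gamma\sm\Gamma_\infty$ moves it off itself. When $\Gamma$ is discrete and torsion-free and $\Gamma_\infty=\langle g_\alpha\rangle$, the {\bit Margulis region} $\{t>\bb_\alpha(r)\}$ has this property, where
\begin{equation}\label{bdf}
\bb_\alpha(r)=c\,\min_{j\geq1}\sqrt{4\sin^2(\pi j\alpha)\,r^2+j^2}
\end{equation}
and $c$ is a universal constant. By \cite[Theorem A]{EZ1}, $\bb_\alpha(r)=O(\sqrt r)$ for every irrational $\alpha$. Apanasov \cite{Ap} and Ohtake \cite{Oh} found groups for which this region cannot be replaced by a horoball. Their groups are infinitely generated, and one might hope that finite generation restores the low-dimensional picture. It does not:

\begin{thmC}
For every Diophantine $\alpha$ there is a finitely generated free discrete group $\Gamma\subset\isom$, with $\Gamma_\infty=\langle g_\alpha\rangle$, which has no precisely invariant horoball based at $\infty$. If $\alpha$ is of bounded type, $\Gamma$ can be chosen so that no region $\{t>f(r)\}$ with $f(r)=o(\sqrt r)$ is precisely invariant.
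\end{thmC}

The idea behind the proofs is the following. The infinite cyclic cover of a fibered hyperbolic $3$-manifold has finitely generated fundamental group, yet it has infinitely many levels, and we use the level to store an integer. In \S\ref{sec:comb} we glue finitely many such covers along geodesics which run through all the levels. If a geodesic climbs at different speeds in the two covers that it joins, crossing it multiplies the stored integer by a rational number. This is enough to simulate a counter machine. The gluings are arranged so that each run of the machine develops in $\HH^4$ along a horocycle, and a periodic run produces a parabolic element fixing the base point of that horocycle. In \S\ref{sec:geo} we prove that different runs never interfere with one another.

The use of fiber subgroups to build exotic groups in $\HH^4$ goes back to Kapovich and Potyagailo \cite{KP} and to Bowditch and Mess \cite{BM}; see the survey \cite{K2}, and \cite{R} for recent examples of a different kind in high dimensions. We also borrow the bending construction \cite{JM}, Stallings' folded graphs \cite{St}, and the practice of using subgroup separability to prepare for a combination theorem, as in \cite{BC}. The encoding of computations by piecewise affine maps of the integers is due to Minsky \cite{M} and Conway \cite{C}. Our method says nothing about dimension $3$, and we make no attempt to estimate $k$.

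\section{Preliminaries}\label{sec:pre}

\subsection*{Rational isometries of $\HH^4$}

We use the hyperboloid model of the quadratic form
$$
Q=-x_0^2+3(x_1^2+x_2^2+x_3^2+x_4^2)
$$
on $\RR^5$, with standard basis $\mathbf e_0,\ldots,\mathbf e_4$. Multiplication by the quaternion $1+i+j$ triples the sum of four squares, so $Q$ is equivalent over $\QQ$ to the standard Lorentz form. Thus the elements of $\isom$ with rational matrices, which we call {\bit $\QQ$-isometries}, form a copy of $\SO(4,1;\QQ)$. Let $\Theta$ be the subgroup which corresponds to $\SO(4,1;\ZZ)$.

The stabilizers of any two lattices in $\QQ^5$ are commensurable. Hence $\Theta$ is commensurable with its conjugates by $\QQ$-isometries, and with the group of isometries whose matrices in the basis $\{\mathbf e_i\}$ are integral. We also recall that rational points are dense in the identity component of the orthogonal group of any non-degenerate rational form.

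Let $\HH^3$ be the hyperplane $x_4=0$. We pass to the upper half-space model in which the null vectors $(3,1,1,1,0)$ and $(3,-1,-1,-1,0)$ represent $\infty$ and $0$. The boundary $\RR^3$ is then identified with the orthogonal complement of these two vectors. Choose Cartesian coordinates $(x,y,z)$ on it whose axes are rational lines, with the $z$-axis along $\mathbf e_4$, and choose the unit of length so that the translation by $(1,0,0)$ is a $\QQ$-isometry. Then $\bd\HH^3$ is the plane $z=0$. The $\QQ$-isometries include non-trivial translations along the $z$-axis and a dense group of rotations about it. Some of these rotations have infinite order, because rational $5\times5$ matrices of finite order have bounded order.

By a {\bit transition} we mean one of the $\QQ$-isometries
$$
\mu_\lambda(x,y,z)=\Big(\lambda x+\frac32,\,-\lambda y,\,-\lambda z\Big)\qquad(\lambda\in\QQ,\ 1\leq\lambda\leq1.01).
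$$
We write $\mu=\mu_1$. Its square is a translation along the $x$-axis. Since a rational unipotent matrix has an integral power, we can fix an even integer $M\geq4$ with $\mu^M\in\Theta$. The group
$$
\Theta'=\bigcap_{j\in\ZZ}\mu^j\Theta\mu^{-j}
$$
has finite index in $\Theta$ and is normalized by $\mu$.

Let $H$ be the box $\{|x|\leq1.45,\ |y|\leq3,\ |z|\leq3\}$.

\begin{lemma}\label{box}
Suppose $F_{j+1}=F_j\nu_j$, where the $F_j$ are isometries and the $\nu_j$ are transitions. Then $F_i(H)\cap F_j(H)=\es$ whenever $j\geq i+2$.
\end{lemma}

\begin{proof}
We may assume that one of the $F_j$ is the identity. Then each $F_j$ is a similarity of some ratio $b_j$ which preserves the oriented $x$-axis and sends the origin to a point $(x_j,0,0)$, where
\begin{equation}\label{rec}
x_{j+1}=x_j+\tfrac32b_j,\qquad b_j\leq b_{j+1}\leq1.01\,b_j.
\end{equation}
If $j\geq i+2$, it follows that $x_j-x_i\geq\frac32(b_i+b_{j-1})>1.45\,(b_i+b_j)$.
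\end{proof}

\subsection*{Cusped $3$-manifold groups}

By a {\bit cusped group} we mean the fundamental group of a non-compact orientable hyperbolic $3$-manifold of finite volume. A homomorphism from such a group to $\QQ$ is {\bit fibered} if it is a non-zero multiple of the homomorphism induced by a fibration over the circle. Its kernel is then a non-trivial finitely generated free group. Fibered homomorphisms form an open subset of the first rational cohomology.

We need the following consequences of Wise's theorem that cusped groups are virtually special \cite{Wi}. Part (ii) uses \cite{CDW}, and part (iii) is Agol's fibering criterion \cite{Ag}. An account of all three can be found in \cite{AFW}.

\begin{theorem}\label{3m}
Let $\Delta$ be a cusped group.
\begin{enumerate}
\item[(i)] Every finitely generated subgroup of $\Delta$ is an intersection of subgroups of finite index.
\item[(ii)] Every geometrically finite subgroup of $\Delta$ is a retract of a subgroup of finite index.
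\item[(iii)] For every non-zero homomorphism $\psi:\Delta\to\QQ$ there is a subgroup of finite index on which $\psi$ is a limit of fibered homomorphisms.
\end{enumerate}
\end{theorem}

\subsection*{Bending}

A {\bit wedge} is the intersection of two closed half-spaces of $\HH^4$ whose bounding hyperplanes cross along a $2$-plane, called its {\bit edge}. Note that a geodesic ray which starts on the edge and passes through another point of the wedge is entirely contained in the wedge.

\begin{lemma}\label{bend}
There are a wedge $W$, with edge $P$ and ideal boundary $L\subset\bd\HH^4$, and groups $\Pi\subset\Delta\subset\Theta'$ with the following properties:
\begin{enumerate}
\item[(i)] $\Delta$ is isomorphic to a cusped group, in which $\Pi$ is the fundamental group of a closed totally geodesic surface. The group $\Pi$ acts cocompactly on $P$ and trivially on the directions normal to $P$.
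\item[(ii)] $\gamma(P)\subset W$ for every $\gamma\in\Delta$.
\item[(iii)] $L$ lies in the interior of $H$.
\item[(iv)] For every transition $\nu$, the intersection $\ell^+_\nu=P\cap\nu(P)$ is a geodesic, and $L\cap\nu(L)$ consists of its two endpoints. If $\ell^-_\nu=\nu^{-1}(\ell^+_\nu)$, then $\ell^+_\nu\neq\ell^-_{\nu'}$ for all transitions $\nu,\nu'$.
\item[(v)] The geodesics $\ell^\pm_\nu$ are the axes of elements $c^\pm_\nu\in\Pi$ with $c^+_\nu=\nu c^-_\nu\nu^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the plane $P=\{x_3=x_4=0\}\subset\HH^3$. For large $N$, let $\Delta_0$ be the group of integral matrices in $\isom$ which fix $\mathbf e_4$ and are congruent to the identity modulo $N$. The restriction of $Q$ to $x_4=0$ has rational null vectors, so $\Delta_0$ is a cusped group. The form $-x_0^2+3x_1^2+3x_2^2$ has none, so the stabilizer $\Pi$ of $P$ in $\Delta_0$ acts cocompactly on $P$. By Pell's equation, every geodesic of $P$ which is defined over $\QQ$ is the axis of an element of $\Pi$.

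For $\gamma\in\Delta_0$, the $x_3$-coordinate of $\gamma\mathbf e_3$ is congruent to $1$ modulo $N$. If it equals $1$, then $\gamma\mathbf e_3-\mathbf e_3$ is a rational vector with $Q=x_3=x_4=0$, so $\gamma\mathbf e_3=\mathbf e_3$. Otherwise $\cosh\dist(P,\gamma(P))\geq N-1$. Thus $\Pi$ acts trivially on the normal directions, and distinct translates of $P$ are far apart.

We now bend $\HH^3$ through a right angle along every translate of $P$. Fix a base point in $\HH^3$ near $P$, on the side $x_3<0$. Given $p\in\HH^3$, list the translates of $P$ crossed by the segment from the base point to $p$. Let $r_i$ be the quarter-turn about the $i$-th of them which takes its forward normal to the direction of $\mathbf e_4$, and set $f(p)=r_1\cdots r_m(p)$. When $p$ is the image of the base point under $\gamma\in\Delta_0$, set $\gamma^*=r_1\cdots r_m\gamma$. Crossing a plane backwards gives the inverse quarter-turn. It follows that $\gamma\mapsto\gamma^*$ is a homomorphism and $f$ is a continuous map with $f\gamma=\gamma^*f$. Moreover, $f$ is the identity on $P$ and $\gamma^*=\gamma$ for $\gamma\in\Pi$. Each $r_i$ is conjugate under $\Delta_0$ to a quarter-turn in the $(x_3,x_4)$-plane, so the matrices $\gamma^*$ are integral. Let $\Delta$ be the group they form.

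Near $P$, the image of $f$ consists of the two faces of a right-angled wedge. Open each face outward by $\pi/12$ to obtain a wedge $W$ of angle $2\pi/3$. Let $p$ lie on a translate of $P$ other than $P$. The map $f$ takes the perpendicular from $P$ to $p$ to a broken geodesic with long pieces and with angles $\geq\pi/2$, which leaves $P$ orthogonally along one of the two original faces. If $N$ is large, the perpendicular bisectors of the successive pieces bound nested half-spaces. Hence $f(p)$ lies beyond the first bisector, and is seen from the initial point within the angle $\pi/12$ of the initial direction. This shows $f(p)\in W\sm P$. It follows that (ii) holds and that $\gamma\mapsto\gamma^*$ is injective, which gives (i).

Next we move $W$ into position. The set $L$ is bounded by two spherical caps which meet along the circle $\bd P$ at the angle $2\pi/3$. After a rotation about $P$ and an orientation-preserving isometry of $\HH^3$, this circle becomes the unit circle in the plane $z=0$, and the caps rise from it into $z>0$ at the angles $\pi/12$ and $3\pi/4$ with the unit disk. Then $L$ lies in the ball of radius $\sqrt2$ about $(0,0,1)$, hence in the interior of $H$. Approximate the rotation and the isometry of $\HH^3$ by $\QQ$-isometries of the same kinds, use them to move $P,W$ and to conjugate $\Pi,\Delta$, and intersect the two groups with $\Theta'$. The last step only passes to subgroups of finite index. Now (i)--(iii) hold, $\bd P$ is a circle in the plane $z=0$ close to the unit circle, and $L\sm\bd P$ lies in $z>0$.

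For a transition $\nu$, the sets $L$ and $\nu(L)$ lie on opposite sides of the plane $z=0$. The circles $\bd P$ and $\nu(\bd P)$ cross at two points, where $x$ is near $3/4$. At the endpoints of $\ell^-_\nu$, the coordinate $x$ is near $-3/4$. This proves (iv).

Finally, $\ell^\pm_\nu$ are defined over $\QQ$, so they are axes of elements of $\Pi$. If $c\in\Pi$ has axis $\ell^+_\nu$, then $\nu^{-1}c\nu$ translates along $\ell^-_\nu$ without rotation and has a power in $\Theta$. The translations of this kind in $\Theta$ form a cyclic group, so a further power lies in $\Pi$. This proves (v).
\end{proof}

We fix the objects of Lemma \ref{bend}, and a point $o\in P$, for the rest of the paper.

\subsection*{Programs}

A {\bit program} is a finite connected directed graph, whose vertices are called {\bit states}, in which each edge $e:v\to w$ carries an {\bit instruction}
\begin{equation}\label{ins}
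(v,\,n_e+d_ek)\longmapsto(w,\,n'_e+d'_ek)\qquad(k\in\ZZ).
\end{equation}
Here $n_e,n'_e$ are integers and $d_e,d'_e$ are positive integers. The {\bit configuration graph} has a vertex $(v,n)$ for every state $v$ and integer $n$, and a directed edge \eqref{ins} for every $e$ and $k$. The program is {\bit reversible} if the domains of its instructions are pairwise disjoint and so are their ranges. In this case each component of the configuration graph is either a cycle or a finite or infinite path.

\begin{theorem}\label{prog}
There is a reversible program with a state $v_0$ for which the set
$$
E=\{n\in\ZZ:(v_0,n)\ \text{lies on a cycle of the configuration graph}\}
$$
is not recursive.
\end{theorem}

Statements of this type are familiar in the theory of reversible computation (compare \cite{KO}). We include a short proof in the Appendix.

\section{Combinatorial construction of the groups}\label{sec:comb}

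Fix a reversible program. To each of its edges assign a {\bit route}, by which we mean a sequence of at least three transitions that begins and ends with $\mu$. Subdivide the edge into one edge for each term of its route, and factor its instruction as
$$
n_e+d_ek\mapsto k\mapsto k\mapsto\cdots\mapsto k\mapsto n'_e+d'_ek.
$$
The result is again a reversible program, whose configuration graph is a subdivision of the old one. From now on we work with the subdivided program, and refer to the old states as {\bit original}.

Each edge $e$ now carries one transition $\nu_e$. All edges leaving a state $v$ carry the same transition $\nu$, and all edges entering $v$ carry the same transition $\nu'$ (take $\mu$ if there are no such edges). We set $\ell^+_v=\ell^+_\nu$, $c^+_v=c^+_\nu$ and $\ell^-_v=\ell^-_{\nu'}$, $c^-_v=c^-_{\nu'}$. Throughout this section $R>0$ is a constant, to be specified in \S\ref{sec:geo}, which depends only on $W$, $o$ and the finitely many transitions in use.

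\subsection*{Matching the speeds}

If $\tau$ is a homomorphism to $\QQ$ from a subgroup of finite index in $\Delta$, and if $c\in\Delta$, we write $\tau(c)$ for $\tau(c^j)/j$, where $c^j$ is any non-trivial power in that subgroup. Let $\rr_v$ be the set of positive rational numbers of the form $\tau(c^+_v)/\tau(c^-_v)$, where $\tau$ is a fibered homomorphism on some subgroup of finite index.

\begin{lemma}\label{dense}
$\rr_v$ contains an open dense subset of $\QQ_{>0}$.
\end{lemma}

\begin{proof}
Since $c^\pm_v$ have different axes, high powers of them freely generate a subgroup of $\Pi$. This subgroup is finitely generated and Fuchsian, hence geometrically finite, so it is a retract of a subgroup $\Delta_1\subset\Delta$ of finite index. Given $\varrho\in\QQ_{>0}$, we can therefore find $\psi,\psi':\Delta_1\to\QQ$ with
$$
\psi(c^+_v)=\varrho,\quad\psi(c^-_v)=1,\quad\psi'(c^+_v)=1,\quad\psi'(c^-_v)=0.
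$$
By Theorem \ref{3m}(iii), on a smaller subgroup of finite index there are fibered homomorphisms $\tau$ arbitrarily close to $\psi$. For each of them, $\tau+\ve\psi'$ is fibered for all small rational $\ve$. Thus $\rr_v$ contains open intervals of $\QQ$ arbitrarily close to $\varrho$.
\end{proof}

\begin{lemma}\label{speed}
There are positive rational numbers $p^\pm_v$ such that $p^-_v/p^+_v\in\rr_v$ for every state $v$, and $d_e\,p^+_v=d'_e\,p^-_w$ for every edge $e:v\to w$.
\end{lemma}

\begin{proof}
At the original states choose $p^\pm_v$ subject only to the first condition. Along a subdivided edge the equations can then be solved one after another, provided that the product of the ratios $p^-_v/p^+_v$ over its interior states has a certain prescribed value in $\QQ_{>0}$. There are at least two interior states. If $U,U'$ are open and dense in $\QQ_{>0}$, then $U$ meets $\varrho/U'$ for every $\varrho$, so $UU'=\QQ_{>0}$. By Lemma \ref{dense}, every value of the product can be achieved.
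\end{proof}

For each $v$, fix a fibered homomorphism $\tau_v:\Delta_v\to\QQ$ which realizes the ratio $p^-_v/p^+_v$. Conjugating a power of $c^+_v$ within $\Pi\cap\Delta_v$, we find an element $c^0_v$ of this group with $\tau_v(c^0_v)\neq0$ whose axis is different from $\ell^\pm_v$. If $m$ is a sufficiently divisible positive integer, the elements
$$
a^\pm_v=(c^\pm_v)^{m p^\pm_v}
$$
are defined and lie in $\Delta_v$ for every $v$, and there is a power $s_v$ of $c^0_v$ with
\begin{equation}\label{height}
\tau_v(a^+_v)=\tau_v(a^-_v)=\tau_v(s_v)\neq0.
\end{equation}
By Lemmas \ref{bend}(v) and \ref{speed}, every edge $e:v\to w$ satisfies
\begin{equation}\label{match}
(a^+_v)^{d_e}\,\nu_e=\nu_e\,(a^-_w)^{d'_e}.
\end{equation}

\begin{lemma}\label{sch}
If $m$ is large, then for each $v$ the elements $a^+_v,a^-_v,s_v$ freely generate a group $\Phi_v$ with the following property. In its Cayley tree, associate to each vertex $\varphi$ the point $\varphi(o)$, and to each line $\varphi\langle a^\pm_v\rangle$ the geodesic $\varphi(\ell^\pm_v)$. If two such vertices or lines are disjoint, the associated subsets of $P$ are at distance at least $R$.
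\end{lemma}

\begin{proof}
The three generators and their inverses have six distinct attracting fixed points. Around these points choose disjoint closed half-planes $U_a\subset P$, one for each of the six letters $a$, which avoid $o$. Let $V_a$ be the closure of $P\sm U_a$. For large $m$, the half-plane $a(V_{a^{-1}})$ lies in $U_a$, at distance at least $R$ from $V_a$. Hence a reduced word beginning with $a$ sends $o$ into $a(V_{a^{-1}})$, and every other reduced word sends $o$ into $V_a$. In particular, the group is free.

Two disjoint vertices or lines are separated by an edge of the tree, which we may assume joins $1$ to $a$. The geodesic associated with a line lies in the closed convex hull of the points associated with its vertices. Thus one of the two sets lies in $V_a$ and the other in $a(V_{a^{-1}})$.
\end{proof}

We fix such an $m$.

\subsection*{The vertex groups}

For an edge $e:v\to w$ and $k\in\ZZ$, set
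$$
u_{e,k}=s_v^{n_e}(a^+_v)^{d_ek}s_v^{-n_e-d_ek},\qquad
u'_{e,k}=s_w^{n'_e}(a^-_w)^{d'_ek}s_w^{-n'_e-d'_ek}.
$$
Suppose a group $G_v\subset\Delta$ contains the $u_{e,k}$ for all $e$ leaving $v$, and the $u'_{e,k}$ for all $e$ entering $v$. We then consider the following indexed family of subsets of $\HH^4$, called {\bit marks}, where $g$ runs over $G_v$:
\begin{enumerate}
\item[$\bullet$] For $n\in\ZZ$, the {\bit site} $(g,n)$ is the point $gs_v^n(o)$.
\item[$\bullet$] For $e$ leaving $v$, the {\bit port} $(g,e)$ is the geodesic $gs_v^{n_e}(\ell^+_v)$. We declare it {\bit incident} to the sites $(gu_{e,k},\,n_e+d_ek)$, $k\in\ZZ$.
\item[$\bullet$] For $e$ entering $v$, the port $(g,e)$ is the geodesic $gs_v^{n'_e}(\ell^-_v)$. It is incident to the sites $(gu'_{e,k},\,n'_e+d'_ek)$, $k\in\ZZ$.
\end{enumerate}
A site together with the ports incident to it will be called a {\bit cluster}.

\begin{lemma}[Separation of marks]\label{sep}
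For each $v$ there is such a group $G_v$ which is non-trivial, finitely generated, free, and normalized by a positive power of $s_v$, and for which any two marks that do not belong to a common cluster are at distance at least $R$.
\end{lemma}

\begin{proof}
We drop the subscript $v$ from $s,a^\pm,\tau,\Phi$. Build a labeled directed graph $Y$ as follows. Start with the integers, and join $n$ to $n+1$ by an edge labeled $s$. For each $e$ leaving $v$ and each $n\in n_e+d_e\ZZ$, attach a new path from $n$ to $n+d_e$ made of $d_e$ edges labeled $a^+$. For fixed $e$ these paths form an embedded line $Y_e$. Do the same for each $e$ entering $v$, using $n'_e,d'_e$ and $a^-$. Different lines $Y_e$ meet only at integers.

By reversibility, no two edges with the same label leave the same vertex or enter the same vertex. Hence reading labels identifies $\pi_1(Y,0)$ with a subgroup $S_0\subset\Phi$, and the universal cover of $Y$ with a subtree of the Cayley tree. The elements $u_{e,k}$ and $u'_{e,k}$ at $v$ are labels of loops, so they lie in $S_0$. The marks with $g\in S_0$ correspond bijectively, in the manner of Lemma \ref{sch}, to the lifts of the integers and of the lines $Y_e$. A port is incident to a site exactly when the lifted line contains the lifted vertex. Two distinct lifts can meet only over an integer, so Lemma \ref{sch} proves the required separation for these marks. Let $C$ be their union.

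Let $D$ be a positive common multiple of all the $d_e$ and $d'_e$. The shift by $D$ is an automorphism of $Y$ with finite quotient. The fundamental group of the quotient is the finitely generated group $S=\langle S_0,s^D\rangle$, and $S\cap\ker\tau=S_0$ by \eqref{height}. The set $C$ is invariant under $S$ and projects to finitely many points and closed geodesics in $P/S$, so $C=S(C_0)$ for some compact set $C_0$.

Only finitely many $\gamma\in\Delta_v$ satisfy $\dist(\gamma(C_0),C_0)<R$. By Theorem \ref{3m}(i), there is a subgroup $\Delta'\supset S$ of finite index in $\Delta_v$ which omits those of them that are not in $S$. Then
\begin{equation}\label{far}
\dist(\gamma(C),C)\geq R\qquad\text{for all}\ \gamma\in\Delta'\sm S.
\end{equation}
Set $G_v=\Delta'\cap\ker\tau$. This group has finite index in $\ker\tau$, so it is non-trivial, finitely generated and free. It is normalized by $s^D$, and $G_v\cap S=S_0$. Consider two marks, indexed by $g,g'\in G_v$. If $gS_0\neq g'S_0$, they are separated by \eqref{far}. If $gS_0=g'S_0$, we apply $g^{-1}$ and return to the case already treated.
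\end{proof}

\subsection*{Necklaces}

Regard the program as a graph of groups with vertex groups $G_v$ and trivial edge groups. Let $\Gamma_0$ be its fundamental group, based at an original state $v_0$. It is a free product of the $G_v$ and a finitely generated free group, so it is itself finitely generated and free.

By a {\bit word} we mean an expression $\omega=g_0e_1^{\pm1}g_1\cdots e_j^{\pm1}g_j$, taken up to the usual cancellations, in which the edges form a path starting at $v_0$ and each $g_i$ lies in the group of the state reached. The group $\Gamma_0$ consists of the words ending at $v_0$, and it acts simply transitively on the words ending at any given state. Let $\rho(\omega)\in\isom$ be the product obtained by substituting
$$
h_e=s_v^{n_e}\,\nu_e\,s_w^{-n'_e}
$$
for each edge $e:v\to w$. In particular, $\rho$ is a representation of $\Gamma_0$.

The Bass--Serre tree $\tree$ has as vertices the cosets $\omega G_v$, where $\omega$ is a word ending at $v$. For each such word and each $e:v\to w$, it has an edge $[\omega,e]$ from $\omega G_v$ to $\omega eG_w$. We transport the marks of $G_v$ to the vertex $\omega G_v$ by means of $\rho(\omega)$. The ports at a vertex then correspond to the edges of $\tree$ at that vertex. The two ports of an edge are the same geodesic, because $h_es_w^{n'_e}(\ell^-_w)=s_v^{n_e}(\ell^+_v)$. The sites are now indexed by pairs $(\omega,n)$, and to each we attach the {\bit frame}
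$$
F=\rho(\omega)s_v^n.
$$
Thus the site is the point $F(o)$. We call $F(H)$ the {\bit box} of the site. Since $s_v$ and $G_v$ lie in $\Delta$, Lemma \ref{bend}(ii) shows that
\begin{equation}\label{inw}
\text{all marks at the vertex of a site with frame $F$ lie in $F(W)$.}
\end{equation}

For each edge $[\omega,e]$ of $\tree$ and each $k\in\ZZ$, draw a {\bit link} from the site $(\omega u_{e,k},\,n_e+d_ek)$ to the site $(\omega eu'_{e,k},\,n'_e+d'_ek)$. By \eqref{match}, the frames $F,F'$ of these sites satisfy
\begin{equation}\label{link}
F'=\rho(\omega)s_v^{n_e}\nu_e(a^-_w)^{d'_ek}=\rho(\omega)s_v^{n_e}(a^+_v)^{d_ek}\nu_e=F\nu_e,
\end{equation}
and the port of $[\omega,e]$ is $F(\ell^+_v)=F(P)\cap F'(P)$.

The sites and links form a graph on which $\Gamma_0$ acts freely. The map $(\omega,n)\mapsto(v,n)$ is a covering which identifies the quotient with the configuration graph. We call the components of the graph of sites {\bit necklaces}. At any site there is at most one incoming and one outgoing link, and they run along different edges of $\tree$. Since $\tree$ is a tree, every necklace embeds in it as a path, possibly infinite or reduced to a point. Every edge of $\tree$ lies in some necklace.

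\section{Geometric analysis of the necklaces}\label{sec:geo}

The {\bit exterior} $Z(\nn)$ of a necklace $\nn$ is the complement in $\bd\HH^4$ of the union of the boxes of its sites. Clearly $Z(\gamma\nn)=\rho(\gamma)(Z(\nn))$ for $\gamma\in\Gamma_0$. Our goal is to show that different necklaces have disjoint exteriors.

We first specify $R$. Choose $0<\eta<\pi/2$ so small that the following conditions hold:
\begin{enumerate}
\item[(a)] The closed $\eta$-neighborhood of $L$, in the visual metric at $o$, lies in $H$.
\item[(b)] For each transition $\nu$ in use, send the two points of $L\cap\nu(L)$ to $0$ and $\infty$ by a M\"obius map. Then $L$ and $\nu(L)$ become cones over disjoint compact subsets of the unit sphere. The angular distance between these subsets is greater than $2\eta$.
\end{enumerate}
This is possible by Lemma \ref{bend}(iii),(iv). Define $R$ by $\tanh(R/2)=\cos\eta$.

For distinct points $p,q\in\HH^4$, let $D(p,q)\subset\bd\HH^4$ be the closed ball cut off by the perpendicular bisector of $[p,q]$ on the side of $q$. Thus
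\begin{equation}\label{cover}
D(p,q)\cup D(q,p)=\bd\HH^4.
\end{equation}
If $\dist(p,q)\geq R$, then in the visual metric at $p$ the ball $D(p,q)$ has radius at most $\eta$. Its center is the endpoint of the ray from $p$ through $q$.

By a {\bit bridge} at a vertex of $\tree$ we mean the shortest segment $[p,q]$ from one mark at that vertex to another, where the two marks do not belong to a common cluster. By Lemma \ref{sep}, bridges have length at least $R$.

\begin{lemma}\label{shadow}
\mbox{}
\begin{enumerate}
\item[(i)] If a bridge $[p,q]$ starts at a site, then $D(p,q)$ lies in the box of that site.
\item[(ii)] Suppose $[p,q]$ and $[p',q']$ are bridges at the two ends of an edge of $\tree$, both starting on the port of that edge. Then $D(p,q)\cap D(p',q')=\es$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $F$ be the frame of the site. The point $p=F(o)$ lies on the edge of $F(W)$, and $q\in F(W)$ by \eqref{inw}. Hence the ray from $p$ through $q$ ends in $F(L)$, and the claim follows from (a).

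(ii) Let $F,F'$ be the frames of the two sites of any link along the given edge, with $F$ at the vertex of $[p,q]$. The port is $\ell=F(P)\cap F'(P)$. As in (i), the rays which extend the two bridges end at points $\xi\in F(L)$ and $\xi'\in F'(L)$. Send the endpoints of $\ell$ to $0$ and $\infty$. By \eqref{link} and (b), the vectors $\xi,\xi'\in\RR^3$ make an angle greater than $2\eta$.

On the visual sphere at $p$, the points $0,\infty$ are opposite poles and the Euclidean rays from $0$ are the meridians. Since the bridge is perpendicular to $\ell$, the point $\xi$ lies on the equator. Hence $D(p,q)$ consists of non-zero vectors which make an angle at most $\eta$ with $\xi$. The same holds for $D(p',q')$ and $\xi'$, so the two balls are disjoint.
\end{proof}

\begin{theorem}[Disjointness of exteriors]\label{ext}
If $\nn\neq\nn'$ are necklaces, then $Z(\nn)\cap Z(\nn')=\es$.
\end{theorem}

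\begin{proof}
Take a shortest path in $\tree$ from $\nn$ to $\nn'$; it is a single vertex if they meet in $\tree$. Cut it into the least possible number $k\geq0$ of consecutive subpaths, called {\bit blocks}, each of which lies in some necklace. Let $y_0,\ldots,y_k$ be the vertices such that the $i$-th block runs from $y_{i-1}$ to $y_i$.

We assign to each block a mark at each of its ends. If the block is a single edge, we take its port at both ends. If it has two or more edges, we choose a necklace containing it and take the sites of that necklace at the two ends. In addition we take the site of $\nn$ at $y_0$ and the site of $\nn'$ at $y_k$. There are now two marks at every $y_i$, an earlier and a later one.

We claim that these two marks do not belong to a common cluster. Suppose they do, and let $\nn''$ be the necklace through the site of that cluster. A block whose mark is in the cluster lies in $\nn''$, whichever kind of mark it has. If $0<i<k$, two consecutive blocks could therefore be merged, contradicting the choice of $k$. If $0=i<k$, then $\nn''=\nn$ would contain the first block, contradicting the choice of the path. The case $0<i=k$ is symmetric, and if $k=0$ we would have $\nn=\nn''=\nn'$. This proves the claim.

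Let $[p_i,q_i]$ be the bridge at $y_i$ from the earlier mark to the later one. For $1\leq i\leq k$, the points $q_{i-1}$ and $p_i$ lie on the two marks of the $i$-th block, and
$$
D(q_{i-1},p_{i-1})\cap D(p_i,q_i)=\es.
$$
Indeed, if the block is a single edge, this is Lemma \ref{shadow}(ii). Otherwise, by Lemma \ref{shadow}(i), the two balls lie in the boxes of two sites which are at least two links apart in one necklace, and these boxes are disjoint by \eqref{link} and Lemma \ref{box}. In view of \eqref{cover}, we obtain
$$
D(q_0,p_0)\subset D(q_1,p_1)\subset\cdots\subset D(q_k,p_k).
$$
By Lemma \ref{shadow}(i), the ball $D(p_0,q_0)$ lies in a box of $\nn$, so $Z(\nn)\subset D(q_0,p_0)$. By the same lemma, $D(q_k,p_k)$ lies in a box of $\nn'$, so it is disjoint from $Z(\nn')$.
\end{proof}

\begin{corollary}\label{klein}
Let $\nn$ be a necklace lying over a component of the configuration graph which is not a cycle, and let $X$ be the union of its boxes. Suppose $g\in\isom$ satisfies $g^j(X)\cap X=\es$ for all $j\neq0$. Suppose also that there is a non-empty open set $U\subset\bd\HH^4$ whose images $g^j(U)$, $j\in\ZZ$, are disjoint from each other and from $X$. Then $\rho$ and $g$ define a discrete and faithful representation of the free group $\Gamma_0*\ZZ$.
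\end{corollary}

\begin{proof}
The component is simply connected, so $\gamma\nn\neq\nn$ for every non-trivial $\gamma\in\Gamma_0$. By Theorem \ref{ext}, $\rho(\gamma)$ maps the complement of $X$ into $X$. Non-trivial powers of $g$ map $X$ into its complement. Hence a product
$$
g^{j_0}\rho(\gamma_1)g^{j_1}\cdots\rho(\gamma_l)g^{j_l},
$$
with $l\geq1$, all $\gamma_i\neq1$ and $j_1,\ldots,j_{l-1}\neq0$, maps $U$ into $g^{j_0}(X)$, which is disjoint from $U$. Thus every non-trivial element of $\Gamma_0*\ZZ$ moves $U$ off itself, and the result follows.
\end{proof}

\section{Undecidability of discreteness and freeness}\label{sec:und}

We can now prove a precise form of Theorems A and B.

\begin{theorem}\label{main}
There are elements $\gamma_1,\ldots,\gamma_l,s\in\SO(4,1;\ZZ)$, a parabolic translation $g_1\in\SO(4,1;\ZZ)$, an irrational screw translation $g_2\in\SO(4,1;\QQ)$, and a non-recursive set $E\subset\ZZ$, such that the groups
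$$
\Gamma_i(n)=\langle\gamma_1,\ldots,\gamma_l,\ s^ng_is^{-n}\rangle\qquad(i=1,2)
$$
have the following properties:
\begin{enumerate}
\item[(i)] If $n\notin E$, both groups are discrete, and free on the displayed generators.
\item[(ii)] If $n\in E$, then $\Gamma_1(n)$ contains a copy of $\ZZ^2$ and $\Gamma_2(n)$ is not discrete.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply the construction of \S\ref{sec:comb} to the program of Theorem \ref{prog}, with base state $v_0$, giving every edge the route which consists of $M$ copies of $\mu$. The groups $G_v$ and the elements $s_v$ lie in $\Theta'$, which is normalized by $\mu$. Hence $\rho(\omega)\in\Theta'\mu^j$, where $j$ is the signed number of edges in $\omega$. If $\omega\in\Gamma_0$, this number is a multiple of $M$, so $\rho(\Gamma_0)\subset\Theta$.

Let $\gamma_1,\ldots,\gamma_l$ be the images of a free basis of $\Gamma_0$, and let $s=s_{v_0}$. Let $g_1\in\Theta$ be a translation along the $z$-axis by a distance greater than $7$. Let $g_2$ be the product of $g_1$ with a rotation about the $z$-axis which is a $\QQ$-isometry of infinite order.

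Fix $n$ and let $\nn$ be the necklace through the site $(1,n)$. By \eqref{link}, its frames have the form $s^n\mu^j$. After conjugating everything by $s^{-n}$, the frames become powers of $\mu$ and the last generator becomes $g_i$.

Suppose $n\notin E$. All boxes of $\nn$ lie in the slab $|z|\leq3$, which is moved off itself by every non-trivial power of $g_i$. Corollary \ref{klein} applies with $U=\{3<z<4\}$ and proves (i).

Suppose $n\in E$. Following $\nn$ once around the cycle through $(v_0,n)$, we arrive at a site $(\gamma,n)$ with $\gamma\in\Gamma_0$. In the original coordinates its frame is $\rho(\gamma)s^n=s^n\mu^j$, where $j$ is a positive multiple of $M$. Thus $s^{-n}\Gamma_i(n)s^n$ contains both $g_i$ and $\mu^j$. Since $M$ is even, $\mu^j$ is a non-trivial translation along the $x$-axis. Together with $g_1$ it generates $\ZZ^2$. Its conjugates by the powers of $g_2$ are infinitely many distinct translations of the same length, so $\Gamma_2(n)$ is not discrete.
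\end{proof}

\begin{proof}[Proof of Theorems A and B]
Set $k=l+1$. The matrices $\gamma_1,\ldots,\gamma_l,s,g_1,g_2$ are fixed and rational, so the generators of $\Gamma_i(n)$ can be computed from $n$. An algorithm for discreteness applied to $\Gamma_2(n)$, or an algorithm for freeness applied to $\Gamma_1(n)$, would then decide whether $n\in E$. This is impossible.
\end{proof}

The set $E$ is recursively enumerable, so its complement is not. Hence no recursively enumerable supply of certificates can account for all the discrete groups in this family, or for all the free ones.

\section{Margulis cusps of finitely generated groups}\label{sec:cusp}

In the previous section all boxes of a necklace had the same size. To prove Theorem C we let them grow slowly. We write $A\asymp B$ when $A/B$ stays between two positive constants.

Let $\alpha$ be Diophantine of exponent $\kappa\geq2$, so $|\alpha-p/q|\geq\operatorname{const.}/q^\kappa$ for all rationals $p/q$ with $q>0$; bounded type is the case $\kappa=2$. By \eqref{bdf}, the quantity $\delta(r)=\bb_\alpha(r)/c$ is the least Euclidean distance by which a non-trivial power of $g_\alpha$ moves a point at distance $r$ from the $z$-axis. The lower bound of \cite[Theorem A]{EZ1} gives
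\begin{equation}\label{low}
\delta(r)\geq\operatorname{const.}\,r^{1/(2\kappa-2)}\qquad(r\geq1).
\end{equation}

\begin{proof}[Proof of Theorem C]
Choose an integer $K\geq2$ so that $\beta=\log2/\log(2K)$ is at most $1/(2\kappa-2)$. If $\alpha$ is of bounded type, take $K=2$ and $\beta=1/2$. Consider the program with two states $A,B$ and the instructions
\begin{align*}
(A,2k)&\mapsto(A,3^Kk), & (A,2k+1)&\mapsto(B,2k+1),\\
(B,3k)&\mapsto(B,2k), & (B,3k\pm1)&\mapsto(A,3k\pm1).
\end{align*}
It is reversible by inspection. The configuration $(A,3)$ has no predecessor, and its component is the ray
$$
(A,3)\mapsto(B,3)\mapsto(B,2)\mapsto(A,2)\mapsto\cdots\mapsto(A,2^K)\mapsto\cdots\mapsto(A,2^{K^2})\mapsto\cdots
$$
The $i$-th round of this ray, from $(A,2^{K^i})$ to $(A,2^{K^{i+1}})$, takes $K^i+K^{i+1}+2$ steps, exactly one of which goes from $B$ to $A$.

Give the two instructions from $B$ to $A$ the route
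$$
\mu,\ \mu_{101/100},\ \mu_{102/101},\ \ldots,\ \mu_{200/199},\ \mu,
$$
whose ratios have product $2$. Give the other instructions the route $\mu,\mu,\mu$. Let $\nn$ be a necklace over the above ray, with frames $F_0,F_1,\ldots$, and conjugate so that $F_0$ is the identity. In the notation of \eqref{rec}, during the $i$-th round we have $b_j\asymp2^i$ and $1+x_j\asymp(2K)^i$. Hence
$$
b_j\asymp(1+x_j)^\beta.
$$

Now conjugate once more, by the similarity $\xi\mapsto(1,0,0)+\ve\xi$ with $0<\ve<1$. The $j$-th box then lies in the ball $B_j$ of radius $5\ve b_j$ about the point $\xi_j=(r_j,0,0)$, where $r_j=1+\ve x_j$. Since $\ve(1+x_j)\leq r_j$, we have $\ve b_j\leq\operatorname{const.}\,\ve^{1-\beta}r_j^\beta$. By \eqref{low}, we can fix $\ve$ so small that
$$
20\,\ve b_j<\delta(r_j)\qquad\text{and}\qquad 10\,\ve b_j<r_j\qquad\text{for all}\ j.
$$

Suppose $g_\alpha^k(B_i)$ meets $B_j$ for some $k\neq0$. By symmetry we may assume $i\geq j$, so $|g_\alpha^k(\xi_i)-\xi_j|\leq10\,\ve b_i$. Comparing distances to the $z$-axis gives $|\xi_i-\xi_j|=|r_i-r_j|\leq10\,\ve b_i$. Thus $|g_\alpha^k(\xi_i)-\xi_i|<\delta(r_i)$, which is a contradiction. Moreover, all the $B_j$ stay at distance at least $1/2$ from the $z$-axis. Corollary \ref{klein} therefore applies to $g_\alpha$, with $U$ the open ball of radius $1/3$ about the origin. It shows that $\Gamma=\langle\rho(\Gamma_0),g_\alpha\rangle$ is discrete and is the free product $\Gamma_0*\langle g_\alpha\rangle$. The stabilizer $\Gamma_\infty$ is cyclic by \cite[Theorem 2.5]{EZ1}. Since $g_\alpha$ belongs to a free basis of $\Gamma$, it generates $\Gamma_\infty$.

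If $F=\rho(\omega)s_v^n$ is any frame, then $F^{-1}\rho(\Gamma_0)F$ contains $s_v^{-n}G_vs_v^n$. By Lemma \ref{sep}, these groups are non-trivial and there are only finitely many of them. Hence there is a constant $C$ such that each site $p_j=F_j(o)$ of $\nn$ is moved a distance at most $C$ by some non-trivial $\gamma_j\in\rho(\Gamma_0)$. Note that $\gamma_j\notin\Gamma_\infty$.

The coordinates of $p_j$ satisfy $t\asymp r_j^\beta$ and $r=r_j+O(r_j^\beta)$, so the same is true of $\gamma_j(p_j)$. Since $r_j\to\infty$, any region $\{t>f(r)\}$ with $f(r)=o(r^\beta)$ contains both $p_j$ and $\gamma_j(p_j)$ for large $j$, and so is not precisely invariant. Taking $f$ constant gives the first assertion of the theorem, and taking $\beta=1/2$ gives the second.
\end{proof}

\section{Appendix: On cycles of reversible programs}

We prove Theorem \ref{prog}. The device of making a computation reversible by walking around its configuration tree is taken from Lange, McKenzie and Tapp \cite{LMT}.

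A counter machine has finitely many states and finitely many counters, each holding a non-negative integer. In each non-halting state it either increments a counter, or tests a counter and decrements it if it is positive; the next state may depend on the outcome of the test. By \cite{M}, there is such a machine for which the set of $m$ such that it halts on the input $(m,0,\ldots,0)$ is not recursive.

Encode the contents $(m_1,m_2,\ldots)$ of the counters by the integer $2^{m_1}3^{m_2}\cdots$, and reserve one more prime $q$ for counting steps. An increment of the counter with prime $p$ becomes the instruction $k\mapsto qpk$. A test becomes the instructions $pk\mapsto qk$ and $pk+i\mapsto q(pk+i)$ for $0<i<p$. Add a new state, with a single instruction $e_0:k\mapsto qk$ leading to the initial state of the machine. This gives finitely many instructions of the form \eqref{ins} whose domains are disjoint, although their ranges need not be.

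Let $Y_m$ be the component of the configuration graph which contains the edge given by $e_0$ and $k=2^m$. Every instruction multiplies the integer by a positive rational number and raises the exponent of $q$ by one. Thus the integers in $Y_m$ are positive and there are no directed cycles in $Y_m$. Since each vertex has at most one outgoing edge, $Y_m$ is a tree. If the machine does not halt on the input $m$, this tree is infinite. If it halts, every vertex of $Y_m$ leads to the halting configuration, in a number of steps bounded by the exponent of $q$ in that configuration. As the degrees are bounded, $Y_m$ is then finite.

A {\bit dart} is an edge of the configuration graph together with a direction of travel. Darts are indexed by triples $(e,\pm,k)$. Fix an ordering of the finitely many pairs $(e,\pm)$. It induces a cyclic order on the darts leaving each vertex. Define a permutation $\sigma$ of the darts by first reversing a dart and then passing to the next dart in this cyclic order.

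Let $D$ be a positive common multiple of all the $d_e$ and $d'_e$. The set of pairs $(e,\pm)$ which occur at a vertex $(v,n)$ depends only on $v$ and the residue of $n$ modulo $D$. Hence, when $(e,\pm)$ and the residue of $k$ modulo $D$ are fixed, the dart $\sigma(e,\pm,k)$ has fixed first two entries, and its last entry is an increasing affine function of $k$. In other words, $\sigma$ is given by finitely many instructions of the form \eqref{ins}, with the pairs $(e,\pm)$ as states. Since $\sigma$ is a permutation, their domains are disjoint and so are their ranges. Keeping only the states connected to $v_0=(e_0,+)$, we obtain a reversible program.

If $Y_m$ is finite, the dart $(e_0,+,2^m)$ is periodic under $\sigma$. Conversely, suppose this dart is periodic. Its orbit is a closed walk in the tree $Y_m$, so it contains the reverse of each of its darts. Being invariant under both reversal and $\sigma$, the orbit contains all the darts at every vertex that it visits. It therefore covers $Y_m$, which must be finite. We conclude that $2^m\in E$ if and only if the machine halts on the input $m$, so $E$ is not recursive. \qed

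\end{document}
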